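\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Levi}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\injdim}{\operatorname{inj.dim}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[On the $q$-completeness of complements of degeneracy loci]
{On the $q$-completeness of complements of degeneracy loci
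and the support of local cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 32F10. Secondary 13D45, 14M12.}

\begin{abstract}
Let $X$ be the locus where a holomorphic $b\times a$ matrix on an
$n$-dimensional Stein manifold has rank less than $t$. We prove that the
complement of $X$ is $q$-complete in the sense of Andreotti and Grauert with
$q=(a+b-2t)\sqrt n+O(1)$, where the error depends only on $a-t$ and $b-t$.
The matrix may be arbitrarily large and arbitrarily degenerate. Our value of
$q$ is optimal for infinitely many $n$, and optimal up to a bounded error for
all $n$. We prove the corresponding theorems for symmetric and alternating
matrices and for positive bundles on compact manifolds. For a Hilbert--Burch
matrix one may take $q=\lfloor\sqrt n\rfloor+1$.
\end{abstract}

\maketitle

\section{Introduction}

All manifolds in this paper are complex and second countable, and all vector
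bundles are holomorphic. The dimension of a module is the dimension of its
support.

Let $R$ be a regular local ring of dimension $n$ containing a field, and let
$I$ be an ideal. Huneke and Sharp \cite{HS} and Lyubeznik \cite{L} bounded the
injective dimension of $H^i_I(R)$ by its dimension, and Hellus \cite{He} asked
when the two agree. By the work of Dorreh \cite{Do} and of Switala and Zhang
\cite{SZ},
\[
\dim_R H^i_I(R)-1\le \injdim_R H^i_I(R)\le \dim_R H^i_I(R).
\]
So the injective dimension is governed by the size of the support. To bound
the support one needs vanishing theorems for the complement of $V(I)$.

In characteristic $p$, Peskine and Szpiro \cite{PS} showed that if $R/I$ is
Cohen--Macaulay then $H^i_I(R)=0$ for $i$ greater than the height of $I$. In
characteristic $0$ this fails for determinantal ideals. The general bounds of
Faltings \cite{Fa} and of Huneke and Lyubeznik \cite{HL} are linear in $n$;
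in height two, Faltings gives vanishing above roughly $n/2$. Bruns and
Schw\"anzl \cite{BS} showed that the $t$-minors of a $b\times a$ matrix can be
replaced, up to radical, by $ab-t^2+1$ equations; see Barile \cite{Ba} for
symmetric and alternating matrices. Lyubeznik, Singh and Walther \cite{LSW},
extending \cite{HKM}, improved the resulting vanishing theorem by one when
$n<ab$. Neither result gives information once $ab-t^2\ge n$.

Over $\C$, the geometric source of such vanishing theorems is convexity. An
$n$-dimensional manifold is \emph{$q$-complete} if it has a smooth exhaustion
function whose Levi form has at least $n-q+1$ positive eigenvalues at every
point. This property controls the cohomology of all coherent analytic sheaves
\cite{AG}, and also the homotopy type. The counterpart of Faltings' theorem is
due to Peternell \cite{Pe} and to Diederich and Forn\ae ss \cite{DF}: the
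complement of a subvariety of pure codimension $c$ in $\PP^n$ is
$(n-\lfloor n/c\rfloor+1)$-complete. We show that for degeneracy loci the
correct order of $q$ is $\sqrt n$, however large the matrix is.

Let $M:E\to F$ be a holomorphic map between bundles of ranks $a\le b$ on an
$n$-dimensional manifold $Y$. Fix $t$ with $1\le t\le a$ and $t<b$, and put
\[
X=\{y\in Y:\rank M(y)<t\},\qquad \alpha=a-t,\qquad\beta=b-t .
\]
We consider three cases. In case (G) the map is arbitrary. In cases (S) and
(A) we have $F=E^\vee\otimes L$ for a line bundle $L$, and $M$ is symmetric or
alternating respectively; in case (A), $t$ is even. A positive integer is
\emph{admissible} if it is even or if we are not in case (A). Define
\[
\begin{array}{c|c|c|c}
 & s_k & N_k & n_k\\ \hline
\text{(G)} & k^2 & (\alpha+k)(\beta+k) & N_k+k\\
\text{(S)} & k(k+1)/2 & s_{\alpha+k} & N_k\\
\text{(A)} & k(k-1)/2 & s_{\alpha+k} & N_k+k
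\end{array}
\qquad\text{and}\qquad q_k=N_k-s_k+1 .
\]
Thus $N_k$ is the number of independent entries of a generic matrix with the
given $\alpha,\beta$ and with $t=k$.

\begin{theorem}[Theorem \ref{main} and Example \ref{sharp}]\label{intro}
Let $k$ be admissible.
\begin{itemize}
\item[(i)] Suppose that $Y$ is Stein, or that $Y$ is compact and there are
metrics on $E$ and $F$ (on $E$ and $L$ in cases {\rm(S)} and {\rm(A)}) which
make $\Hom(E,F)$ Griffiths positive. If $n\le n_k$, then $Y\setminus X$ is
$q_k$-complete.
\item[(ii)] For every $n\ge N_k$ there is an example with $Y$ Stein in which
$Y\setminus X$ is not $(q_k-1)$-complete.
\end{itemize}
\end{theorem}

Nothing is assumed about the codimension of $X$ or about the loci of smaller
rank. For the maximal minors of an $(a+1)\times a$ matrix the theorem gives
$q=\lfloor\sqrt n\rfloor+1$. For the submaximal Pfaffians of an alternating
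matrix of odd size it gives $q<\sqrt{2n}+2$. These two cases include all
Cohen--Macaulay germs of codimension two and all Gorenstein germs of
codimension three.

Bounds for the dimension and the injective dimension of local cohomology
follow (Corollary \ref{lc}). So does a Lefschetz theorem for homotopy groups
in degrees up to $n-q_k$ (Corollary \ref{lef}). For comparison, Debarre's
Lefschetz theorem \cite[Th\'eor\`eme 2.2]{De}, which builds on \cite{FL1} and
requires only ampleness, concerns cohomology in degrees at most about
$2\sqrt n$.

As in Barth's work on submanifolds of $\PP^n$ \cite{Bar}, the exhaustion is
made from a distance function. We use the distance from $M(y)$ to the matrices
of rank less than $t$. After smoothing, its Levi form has many nonpositive
directions only near points where many singular values of $M$ coincide. By the
rule of von Neumann and Wigner \cite{NW}, a $k$-fold eigenvalue of a Hermitian
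matrix is a condition of real codimension $k^2-1$. So for a generic metric
only $O(\sqrt n)$ nonzero singular values coincide. A refinement of this count
for first jets gives the sharp constant.

Section 2 fixes notation and collects the facts we quote. Section 3 contains
the choice of the metric, the estimate of the Levi form, and the example. The
main theorem and its consequences are proved in Section 4.

\section{Preliminaries}

We keep the notation of the introduction and write $U=Y\setminus X$. The
number $q_k-1$ equals $\alpha\beta+k(\alpha+\beta)$ in case (G) and
$s_\alpha+k\alpha$ in the other two cases. Since $t<b$, it is strictly
increasing in $k$, and
\begin{equation}\label{qk}
q_k-1\ge k .
\end{equation}

\textbf{Convexity.}
For a smooth real function $\varphi$ and $\xi\in T_yY$, the Levi form
$\Levi\varphi(\xi)$ is the coefficient of $|s|^2$ in the Taylor expansion of
$\varphi(y+s\xi)$, $s\in\C$, in holomorphic coordinates. We say that $\varphi$
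is \emph{$q$-convex} if $\Levi\varphi$ has at least $n-q+1$ positive
eigenvalues everywhere.

\begin{remark}\label{facts}
The following facts are needed only for the example and the corollaries.
\begin{itemize}
\item[a)] A $q$-convex exhaustion can be approximated by a $q$-convex Morse
exhaustion, and the critical points of the latter have index at most $n+q-1$.
Hence a $q$-complete $n$-manifold has the homotopy type of a CW complex of
dimension at most $n+q-1$.
\item[b)] Let $X$ be a closed subvariety of a smooth complex variety of
dimension $N$, with a Whitney stratification. Suppose that, for each stratum
$S$, the link of a transversal slice of $X$ along $S$ has zero reduced
rational cohomology in degrees $\le N-\dim S-q-2$. Then the local cohomology
sheaves of the structure sheaf with support in $X$ vanish in degrees $>q$
\cite[Corollary 3]{RSW}. (As explained there, the algebraic case goes back to
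Ogus.)
\item[c)] In a regular local ring, an ideal of height two with
Cohen--Macaulay quotient is generated by the maximal minors of an
$(a+1)\times a$ matrix. An ideal of height three with Gorenstein quotient is
generated by the submaximal Pfaffians of an alternating matrix of odd size
\cite[Theorems 1.4.17 and 3.4.1]{BH}. The same holds for homogeneous ideals in
a polynomial ring. In the first situation $n_k=(k+1)^2-1$, in the second
$n_k=k(k+3)/2$, and in both $q_k=k+1$.
\end{itemize}
\end{remark}

\textbf{Metrics.}
Give $E$ and $F$ Hermitian metrics. In cases (S) and (A), the metric on $F$ is
always the one induced by metrics on $E$ and $L$. Let $z$ be coordinates
centered at $y$. Every orthonormal basis of $E_y$ extends to a holomorphic
frame, called \emph{normal}, in which the matrix of the metric is
\[
h_E(z)=1-\theta_E(z)+O(|z|^3),\qquad
\theta_E(z)=\sum\theta_{ij}z_i\bar z_j ;
\]
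see \cite[Chapter V, \S12]{Dem}. The Hermitian endomorphism $\theta_E(\xi)$ of
$E_y$ is the curvature in the direction $\xi$. In normal frames for $E$ and
$F$, the Chern derivative $\nabla_\xi M$ at $y$ is the ordinary derivative. We
will use two conditions on the metrics:
\begin{itemize}
\item[(P1)] $\langle\theta_F(\xi)g,g\rangle>\langle\theta_E(\xi)e,e\rangle$
for all $y$, all nonzero $\xi\in T_yY$, and all unit vectors $e\in E_y$ and
$g\in F_y$.
\item[(P2)] The set $\{|M|\ge c\}$ is compact for every $c>0$, where $|M|$ is
the Hilbert--Schmidt norm.
\end{itemize}

\begin{remark}\label{P}
Both conditions can be met in the situations of Theorem \ref{intro}(i). If $Y$
is compact, (P2) is automatic and (P1) is Griffiths positivity of $\Hom(E,F)$
tested on maps of rank one. If $Y$ is Stein, let $\psi$ be a strictly
plurisubharmonic exhaustion and start with any metrics. Multiply the metric of
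$F$, or of $L$, by $e^{-\chi\circ\psi}$ with $\chi$ convex and increasing.
This adds $\Levi(\chi\circ\psi)\ge\chi'(\psi)\Levi\psi$ to $\theta_F$. So (P1)
and (P2) hold if $\chi$ grows fast enough.
\end{remark}

\begin{remark}\label{svd}
At each point there are orthonormal bases $e_1,\dots,e_a$ of $E_y$ and
$g_1,\dots,g_b$ of $F_y$ with $Me_j=\sigma_jg_j$ and $\sigma_j\ge0$. The
numbers $\lambda_j=\sigma_j^2$ are the eigenvalues of $M^*M$.

In cases (S) and (A), the normal forms of symmetric and alternating forms
under the unitary group let us take $g_j=\pm e_{j'}^\vee\otimes\ell$. Here
$\ell\in L_y$ is a unit vector and $j\mapsto j'$ is an involution with
$\lambda_{j'}=\lambda_j$. The involution is the identity in case (S). In case
(A) it fixes only indices with $\lambda_j=0$. We call such bases
\emph{adapted}.
\end{remark}

\section{Preliminary lemmas}

The goal of this section is Proposition \ref{key}, which provides convex
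functions on compact subsets of $U$. Fix an admissible $k$ with $n\le n_k$.
Put $q=q_k$, and let $k^+$ be the next admissible integer after $k$.

We first choose the metric $h=h_E$. The metric of $F$ in case (G), or of $L$
in cases (S) and (A), stays fixed. Define a form $\Omega$ on $E_y$ and, for
$\xi\in T_yY$, a form $\Omega_\xi$, by
\[
\begin{array}{lll}
\Omega(e,e')=\langle Me,Me'\rangle, &
\Omega_\xi(e,e')=\langle(\nabla_\xi M)e,Me'\rangle & \text{in case (G)},\\[2pt]
\Omega(e,e')=M(e,e'), & \Omega_\xi(e,e')=(\nabla_\xi M)(e,e') &
\text{in cases (S), (A)}.
\end{array}
\]
The form $\Omega$ does not depend on $h$. Call a subspace $V\subset E_y$
\emph{round} if
\begin{itemize}
\item[(R1)] $\Omega|_V$ is nondegenerate;
\item[(R2)] the orthogonal complements of $V$ for $h$ and for $\Omega$ agree;
\item[(R3)] in some $h$-orthonormal basis of $V$, the matrix of $\Omega|_V$ is
a multiple of the identity, or of the standard symplectic matrix in case (A).
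\end{itemize}
Vectors of an adapted basis with the same $\sigma_j>0$ span a round subspace,
provided their index set is stable under $j\mapsto j'$.

A \emph{bad triple} $(y,V,W)$ consists of a point $y\in Y$, a round subspace
$V\subset E_y$ of dimension $k^+$, and a subspace $W\subset T_yY$ of dimension
$q$, such that
\begin{equation}\label{bad}
\Omega_\xi|_V\in\C\cdot\Omega|_V\qquad\text{for all }\xi\in W .
\end{equation}

\begin{lemma}\label{generic}
If there are metrics satisfying {\rm(P1)} and {\rm(P2)}, then there are such
metrics which have no bad triple.
\end{lemma}

\begin{proof}
We may assume $q\le n$. Write $v=k^+$. Whether $(y,V,W)$ is bad depends only
on the first jet of $h$ at $y$. In a holomorphic frame, this jet consists of a
positive Hermitian matrix $h$ and an arbitrary $\C$-linear map
$\xi\mapsto\partial_\xi h$ into the $a\times a$ matrices. The jets at $y$
therefore form a space of real dimension $\Delta=a^2+2na^2$. Fix $y$, $W$, and
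a subspace $V$ satisfying (R1). We count the conditions on the jet.

Condition (R2) says that $h$ vanishes on $V\times V^{\perp_\Omega}$. This has
real codimension $2v(a-v)$.

Condition (R3) says that $h|_V$ lies in one orbit of the product of the
positive scalars and the isometry group of $\Omega|_V$. That group is $U(v)$,
$O(v,\C)$ or $Sp(v,\C)$. The orbit has real dimension $1$, $1+v(v-1)/2$ or
$1+v(v+1)/2$ respectively. In each case its codimension is $s_v-1$.

For \eqref{bad}, put $\Gamma_\xi=h^{-1}\partial_\xi h$. Up to terms
independent of $\partial h$, the form $\Omega_\xi(e,e')$ is
$-\Omega(\Gamma_\xi e,e')$ in case (G), and
$-\Omega(\Gamma_\xi e,e')-\Omega(e,\Gamma_\xi e')$ in the other cases. By
(R1), as $\Gamma_\xi$ runs over $\End E_y$, the restriction to $V$ runs over
all sesquilinear, symmetric or alternating forms on $V$. These make up a space
of complex dimension $s_v$. So, for given $h$, \eqref{bad} is an affine
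condition of complex codimension $q(s_v-1)$ on $\partial h$.

Now let $(y,V,W)$ vary. Locally $\Omega|_V$ can be brought smoothly to
standard form. Hence the quadruples consisting of a triple and a jet for which
it is bad form a smooth manifold $\Sigma$. The triple has
$2n+2v(a-v)+2q(n-q)$ real parameters, so
\[
\dim\Sigma=\Delta+2n-(s_v-1)-2q(s_v-1-n+q).
\]
The difference $s_v-s_k$ is $2k+1$ in cases (G) and (A), and $k+1$ in case
(S). Thus $n\le n_k$ gives
\[
s_v-1-n+q=(s_v-s_k)+N_k-n\ge k+1 .
\]
By \eqref{qk},
\[
q(k+1)>(q-1)k+(q-1)+k\ge s_k+(q-1)+k=N_k+k\ge n .
\]
Therefore $\dim\Sigma<\Delta$.

Cover $\Sigma$ by countably many compact sets $\Sigma_i$, each lying over a
coordinate ball on which $E$ is trivial. The metrics whose jets avoid the
image of $\Sigma_i$ form an open set in the Whitney $C^\infty$ topology. This
set is also dense. Indeed, take a cutoff function $\eta$ on the ball which is
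$1$ near the projection of $\Sigma_i$, and consider
\[
h+\eta A,\qquad A(z)=A_0+\sum_j(A_jz_j+A_j^*\bar z_j),\quad A_0=A_0^* .
\]
If $\eta=1$ near $y$, each jet at $y$ is obtained from exactly one $A$. So the
unwanted $A$ lie in a smooth image of an open subset of $\Sigma$. As
$\dim\Sigma<\Delta$, they have measure zero.

The Whitney topology has the Baire property \cite[Chapter II, \S3]{GG}, so the
metrics without bad triples are dense. The metrics which satisfy (P1) and lie
strictly between $h/2$ and $2h$ form a neighborhood of the given metric $h$,
and they satisfy (P2).
\end{proof}

Put $m=\alpha+1$. In what follows, $J$ runs over the $m$-element subsets of
$\{1,\dots,a\}$, and $\lambda_J=\sum_{j\in J}\lambda_j$. For real $p>0$ define
functions on $Y$ by
\[
d=\min_J\lambda_J,\qquad
\varphi_p=\frac1p\log\sum_Je^{-p\lambda_J}
=\frac1p\log\tr\textstyle\bigwedge^m\!\big(e^{-pM^*M}\big).
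\]
The function $d$ is continuous, $d\le|M|^2$, and $d>0$ exactly on $U$. The
function $\varphi_p$ is smooth in $(y,p)$. It is the logarithm of an $\ell^p$
norm, so it decreases to $-d$ as $p\to\infty$. Set
\[
\pi_J=\frac{e^{-p\lambda_J}}{\sum_{J'}e^{-p\lambda_{J'}}},\qquad
P_j=\sum_{J\ni j}\pi_J,\qquad
r_{jl}=\sum_{J\ni j,\ J\not\ni l}\pi_J\quad(j\ne l).
\]
Then $\sum_jP_j=m$. Exchanging $j$ and $l$ shows that
$r_{jl}=e^{-p(\lambda_j-\lambda_l)}r_{lj}$. Hence
\begin{equation}\label{c}
c_{jl}:=\frac{P_l-P_j}{\lambda_j-\lambda_l}
=p\,r_{lj}\,\frac{1-e^{-x}}{x}\ \ge 0,
\qquad\text{where } x=p(\lambda_j-\lambda_l).
\end{equation}
The last expression defines $c_{jl}$ by continuity when $\lambda_j=\lambda_l$.

\begin{lemma}\label{levi}
Let $\xi\in T_yY$, and let $\delta=(\delta_{jl})$ be the $b\times a$ matrix of
$\nabla_\xi M$ in adapted bases. Put
\[
\gamma_l=\langle\theta_F(\xi)g_l,g_l\rangle-\langle\theta_E(\xi)e_l,e_l\rangle,
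\qquad x_J=\sum_{j\in J}\sigma_j\delta_{jj}.
\]
Then $\partial\varphi_p(\xi)=-\sum_jP_j\sigma_j\delta_{jj}$ and
$\Levi\varphi_p(\xi)=S_1-S_2+S_3+S_4$, where
\begin{align*}
S_1&=\sum_{l\le a}\lambda_lP_l\gamma_l, &
S_2&=\sum_{j\le b,\ l\le a}P_l|\delta_{jl}|^2,\\
S_3&=\frac p2\sum_{J,J'}\pi_J\pi_{J'}|x_J-x_{J'}|^2, &
S_4&=\sum_{j,l\le a,\ j\ne l}\lambda_jc_{jl}|\delta_{jl}|^2 .
\end{align*}
\end{lemma}

\begin{proof}
Let $f(\lambda)=\frac1p\log\sum_Je^{-p\lambda_J}$. Its first derivatives are
$f_j=-P_j$. Its Hessian $(f_{jl})$ is $p$ times the covariance matrix of the
indicator vector of $J$ for the weights $\pi_J$. Regard $f$ as a smooth
function of a Hermitian matrix, through the eigenvalues. At
$\Lambda=\operatorname{diag}(\lambda_j)$ we have
\begin{equation}\label{taylor}
f(\Lambda+A)=f(\Lambda)-\sum_jP_jA_{jj}+\frac12\sum_{j,l}f_{jl}A_{jj}A_{ll}
+\frac12\sum_{j\ne l}c_{jl}|A_{jl}|^2+O(|A|^3);
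\end{equation}
compare \cite{LS}. For distinct $\lambda_j$ this follows from the expansion
\[
\lambda_j+A_{jj}+\sum_{l\neq j}\frac{|A_{jl}|^2}{\lambda_j-\lambda_l}+O(|A|^3)
\]
of the eigenvalues of $\Lambda+A$. The general case follows because the Taylor
coefficients are continuous in $\Lambda$.

Extend the adapted bases to normal frames, and write $M_0=M(y)$. At the point
$y+s\xi$ we have $\varphi_p=f(N^*N)$, where
\[
N=h_F^{1/2}Mh_E^{-1/2}=M_0+s\delta+s^2\delta'+|s|^2\kappa+O(|s|^3)
\]
and $\kappa=\frac12(M_0\theta_E(\xi)-\theta_F(\xi)M_0)$. Put $C=M_0^*\delta$,
so that $C_{jl}=\sigma_j\delta_{jl}$. Modulo terms in $s^2$ and $\bar s^2$ and
terms of order three,
\[
N^*N=\Lambda+sC+\bar sC^*+|s|^2(\delta^*\delta+M_0^*\kappa+\kappa^*M_0).
\]
The $l$-th diagonal entry of the last bracket is
$\sum_j|\delta_{jl}|^2-\lambda_l\gamma_l$. Substitute in \eqref{taylor} and
take the coefficient of $|s|^2$. The three sums contribute $S_1-S_2$, $S_3$
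and $S_4$ respectively. The coefficient of $s$ is the stated value of
$\partial\varphi_p(\xi)$.
\end{proof}

Say that a smooth real function $\varphi$ is \emph{tangentially $q$-convex} at
$y$ if $\ker\partial\varphi\subset T_yY$ contains no $q$-dimensional subspace
on which $\Levi\varphi\le0$. Critical points are allowed here.

\begin{proposition}\label{key}
Suppose that the metrics satisfy {\rm(P1)} and have no bad triple. For every
compact set $K\subset U$ there is $p_K$ such that, for all $p\ge p_K$, the
function $\varphi_p$ is tangentially $q$-convex at every point of $K$.
\end{proposition}

\begin{proof}
Otherwise there are $p_\nu\to\infty$, points $y_\nu\in K$, and $q$-dimensional
subspaces $W_\nu\subset\ker\partial\varphi_{p_\nu}$ of $T_{y_\nu}Y$ on which
$\Levi\varphi_{p_\nu}\le0$. Choose adapted bases at $y_\nu$. After passing to
a subsequence, the involution and the signs of Remark \ref{svd} are constant,
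$y_\nu\to y\in K$, $W_\nu\to W$, and the bases and all weights $\pi_J^\nu$
converge. The limiting bases are adapted at $y$. Symbols without the index
$\nu$ denote limits. Partition $\{1,\dots,a\}$ into
\[
\cB=\{j:P_j=1\},\qquad\cV=\{j:0<P_j<1\},\qquad\cZ=\{j:P_j=0\},
\]
and put $u=|\cB|$ and $v=|\cV|$. In cases (S) and (A) these three sets are
stable under the involution. From $\sum P_j=m$ we get $u=\alpha+1$ if $v=0$,
and $u\le\alpha$ if $v>0$. Also
\begin{equation}\label{pos}
\sum_l\lambda_lP_l=\sum_J\pi_J\lambda_J\ge d(y)>0 .
\end{equation}

\textbf{Claim 1.} \emph{If $j,l\in\cV$ are distinct, then $r_{jl}>0$ and
$p_\nu(\lambda^\nu_j-\lambda^\nu_l)$ has a finite limit. The numbers
$\lambda_j$ with $j\in\cV$ are equal and positive.}

Since $P_j>0$ and $P_l<1$, there are sets $J\ni j$ and $J'\not\ni l$ of
positive limit weight. If $l\notin J$ or $j\in J'$, then $r_{jl}>0$.
Otherwise choose $i\in J'\setminus J$, and put
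\[
J_1=(J\setminus\{l\})\cup\{i\},\qquad J_2=(J'\setminus\{i\})\cup\{l\}.
\]
Then $\pi^\nu_{J_1}\pi^\nu_{J_2}=\pi^\nu_J\pi^\nu_{J'}$, so $\pi_{J_1}>0$ and
again $r_{jl}>0$. By symmetry $r_{lj}>0$. Hence
$p_\nu(\lambda^\nu_j-\lambda^\nu_l)=\log(r^\nu_{lj}/r^\nu_{jl})$ converges,
and in particular $\lambda_j=\lambda_l$.

A set $J$ of positive limit weight minimizes $\lambda_J$ at $y$. For $j\in\cV$
there is such a set not containing $j$. Thus
$\lambda_j\ge\max_{i\in J}\lambda_i\ge d(y)/m>0$, and Claim 1 follows. Note
that $v$ is therefore even in case (A).

\smallskip
For $\xi\in W$, choose $\xi_\nu\in W_\nu$ tending to $\xi$. The matrices
$\delta^\nu$ of $\nabla_{\xi_\nu}M$ tend to the matrix $\delta$ of
$\nabla_\xi M$. Let $S_i^\nu$ be the terms of Lemma \ref{levi} for $\xi_\nu$.
They are all nonnegative, $S_2^\nu$ is bounded, and
\begin{equation}\label{ineq}
S_1^\nu+S_3^\nu+S_4^\nu\le S_2^\nu .
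\end{equation}
Moreover, $\partial\varphi_{p_\nu}(\xi_\nu)=0$ gives
\begin{equation}\label{trace}
\sum_jP_j\sigma_j\delta_{jj}=0 .
\end{equation}

\textbf{Claim 2.} \emph{The submatrix $(\delta_{jl})_{j,l\in\cV}$ is scalar.}

Let $j,l\in\cV$ be distinct. By Claim 1 and \eqref{c},
$\lambda_j^\nu c^\nu_{jl}\to\infty$. Since $S_4^\nu$ is bounded,
$\delta_{jl}=0$. By Claim 1 again, there is a set $J$ of positive limit weight
with $l\in J$ and $j\notin J$, and $J'=(J\setminus\{l\})\cup\{j\}$ also has
positive limit weight. Since $S_3^\nu$ is bounded, $x_J=x_{J'}$. As
$\sigma_j=\sigma_l>0$, this says that $\delta_{jj}=\delta_{ll}$.

\smallskip
Define the \emph{block} of a $b\times a$ matrix by deleting the rows and the
columns indexed by $\cZ$.

\textbf{Claim 3.} \emph{The linear map which sends $\xi\in W$ to the block of
$\delta$ is injective.}

Suppose that $\xi\ne0$ and that the block is zero. The term
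$P^\nu_l|\delta^\nu_{jl}|^2$ of $S_2^\nu$ tends to $0$ if $l\in\cZ$, and also
if $(j,l)$ lies in the block. For the remaining terms, $j\in\cZ$ and
$l\notin\cZ$. For large $\nu$ we then have $P_l^\nu>P_j^\nu$, so
$\lambda_j^\nu>\lambda_l^\nu\ge0$ by \eqref{c}, and
\[
\lambda_j^\nu c_{jl}^\nu
=\frac{\lambda_j^\nu}{\lambda_j^\nu-\lambda_l^\nu}\,(P_l^\nu-P_j^\nu)
\ge P_l^\nu-P_j^\nu .
\]
Since $P_j^\nu\to0$, we obtain $\limsup(S_2^\nu-S_4^\nu)\le0$. On the other
hand, $S_1^\nu$ has a positive limit by (P1) and \eqref{pos}. This contradicts
\eqref{ineq} and proves Claim 3.

\smallskip
We now count dimensions. In case (G) the blocks form a space of dimension
$(u+v)(u+v+b-a)$. In cases (S) and (A), a block amounts to the restriction of
a symmetric or alternating form to the span of the $e_j$ with $j\notin\cZ$, so
the blocks form a space of dimension $s_{u+v}$. When $v>0$, Claim 2 imposes
$s_v-1$ independent linear conditions on this space. Equation \eqref{trace}
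involves only the block. It imposes one further condition, because the block
of $M(y)$ satisfies the conditions of Claim 2 but, by \eqref{pos}, does not
satisfy \eqref{trace}.

If $v=0$, Claim 3 gives $q=\dim W\le N_1-1$. This is at most $q_1-1$ in cases
(G) and (S), and at most $q_2-1$ in case (A). That contradicts $q=q_k$. So
$v>0$ and $u\le\alpha$, and
\[
q_k=\dim W\le N_v-s_v=q_v-1 .
\]
Hence $v\ge k^+$. Choose $k^+$ indices in $\cV$, forming a set stable under
the involution in case (A), and let $V$ be the span of the corresponding
$e_j$. By Claim 1 the subspace $V$ is round, and by Claim 2 condition
\eqref{bad} holds. Thus $(y,V,W)$ is a bad triple, contrary to hypothesis.
\end{proof}

The next example proves Theorem \ref{intro}(ii). The computation is the one
behind the lower bounds for arithmetic rank in \cite{BS} and \cite{Ba}.

\begin{example}\label{sharp}
Let $k$ be admissible and let $n\ge N_k$ be arbitrary. Identify $\C^{N_k}$
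with the space of matrices of the given type with $a=\alpha+k$ and
$b=\beta+k$. Let $U_0$ be the set of those of rank at least $k$. We use
coefficients in $\Z/2$.

The matrices of rank exactly $r$ form a fiber bundle $O_r$ over a Grassmannian
or a product of two Grassmannians. The fiber is $GL_r$, $GL_r/O(r,\C)$ or
$GL_r/Sp(r,\C)$. It has complex dimension $s_r$ and is homotopy equivalent to
a closed connected manifold of real dimension $s_r$. By Poincar\'e duality and
the Leray spectral sequence, $H^i_c(O_r)=0$ for $i<s_r$ and
$H_c^{s_r}(O_r)\ne0$.

The set $O_k$ is closed in $U_0$, and the other strata have $s_r\ge s_k+2$. So
$H_c^{s_k}(U_0)\cong H_c^{s_k}(O_k)\ne0$. By duality, $U_0$ has nonzero
homology in degree $2N_k-s_k=N_k+q_k-1$.

Take $Y=\C^{N_k}\times(\C^*)^{n-N_k}$, with the generic matrix and $t=k$. Then
$U=U_0\times(\C^*)^{n-N_k}$ has nonzero homology in degree $n+q_k-1$. By
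Remark \ref{facts}(a), it is not $(q_k-1)$-complete. Adding a constant
invertible diagonal block gives arbitrarily large matrices with the same
$\alpha$, $\beta$ and $X$.
\end{example}

\section{Main theorem}

It remains to assemble the functions $\varphi_p$ into one exhaustion. Together
with Remark \ref{P}, the following result gives Theorem \ref{intro}(i).

\begin{theorem}\label{main}
Assume that we are in one of the cases {\rm(G)}, {\rm(S)}, {\rm(A)}, and that
there are metrics satisfying {\rm(P1)} and {\rm(P2)}. If $k$ is admissible and
$n\le n_k$, then $Y\setminus X$ is $q_k$-complete.
\end{theorem}

\begin{proof}
Put $q=q_k$. By Lemma \ref{generic} we may assume that there is no bad triple.
By (P2), the set $K_\tau=\{d\ge\tau\}$ is a compact subset of $U$ for each
$\tau>0$. These sets grow as $\tau$ decreases. So Proposition \ref{key}
provides a smooth nonincreasing function $p(\tau)\ge1/\tau$ on $(0,\infty)$
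such that $\varphi_{p(\tau)}$ is tangentially $q$-convex at every point of
$K_\tau$. Consider
\[
\Psi(y,\tau)=\tau+\varphi_{p(\tau)}(y),\qquad y\in U,\ \tau>0 .
\]
Since $\varphi_p$ is nonincreasing in $p$, we have
$\partial\Psi/\partial\tau\ge1$. Also $\Psi(y,\tau)\to-d(y)<0$ as $\tau\to0$,
and $\Psi(y,\tau)\ge\tau-d(y)$. Hence $\Psi(y,\cdot)$ has a unique zero
$\tau(y)$. It depends smoothly on $y$, and $0<\tau(y)\le d(y)$. The function
$\rho=1/\tau$ is therefore a smooth exhaustion of $U$.

We claim that $\rho$ is tangentially $q$-convex everywhere. Fix $y_0\in U$,
and put $c=\tau(y_0)$ and $\varphi=\varphi_{p(c)}$. Then $y_0\in K_c$, so
$\varphi$ is tangentially $q$-convex at $y_0$. We have
\[
c+\varphi(y)=\Psi(y,c)-\Psi(y,\tau(y))=\mu(y)\,(c-\tau(y))
\]
with $\mu\ge1$ smooth, and both sides vanish at $y_0$. Consequently
$\partial\varphi$, $\partial\tau$ and $\partial\rho$ have the same kernel at
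$y_0$. On this kernel
\[
\Levi\varphi=-\mu\,\Levi\tau=\mu c^2\,\Levi\rho .
\]
This proves the claim.

Thus, at each point, the restriction of $\Levi\rho$ to $\ker\partial\rho$ has
at most $q-1$ nonpositive eigenvalues. It follows that
$\Levi\rho+A|\partial\rho|^2$ has at least $n-q+1$ positive eigenvalues when
$A$ is large. This is clear at a critical point. At any other point, adjoin a
vector outside $\ker\partial\rho$ to a maximal positive subspace of
$\ker\partial\rho$. The property persists at nearby points and for larger $A$,
so one value $A(s)\ge0$ works on the whole compact set $\{\rho\le s\}$.

Choose a smooth function $\chi$ with $\chi'>0$ and
$\chi''(s)/\chi'(s)\ge A(\lceil s\rceil)$ for $s>0$. Then $\chi\circ\rho$ is
an exhaustion of $U$, and
\[
\Levi(\chi\circ\rho)
=\chi'(\rho)\Big(\Levi\rho+\frac{\chi''(\rho)}{\chi'(\rho)}|\partial\rho|^2\Big)
\]
has at least $n-q+1$ positive eigenvalues at every point.
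\end{proof}

\begin{remark}
Fix the case and the numbers $\alpha,\beta$. Let $q(n)$ be the least $q$ for
which $Y\setminus X$ is $q$-complete for all $n$-dimensional Stein manifolds
$Y$ and all $M$. By Theorem \ref{main} and Example \ref{sharp},
\[
q(n)=q_k\ \text{ if }N_k\le n\le n_k,\qquad
q_k\le q(n)\le q_{k^+}\ \text{ if }N_k\le n\le N_{k^+}.
\]
So $q(n)=(\alpha+\beta)\sqrt n+O(1)$ in case (G), and
$q(n)=\alpha\sqrt{2n}+O(1)$ in cases (S) and (A). We have not determined
$q(n)$ exactly for the intermediate values of $n$.
\end{remark}

By \cite{AG}, the theorem gives $H^i(Y\setminus X,\mathcal F)=0$ for every
coherent analytic sheaf $\mathcal F$ on $Y\setminus X$ and all $i\ge q_k$. We
close with its consequences for topology and local cohomology.

\begin{corollary}\label{link}
Let $M$ be a holomorphic matrix near $0\in\C^n$, and suppose that $0\in X$.
Let $K$ be the link of $X$ at $0$. If $k$ is admissible and $n\le n_k$, then
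$\widetilde H_i(K;\Z)=0$ for $i\le n-q_k-2$.
\end{corollary}

\begin{proof}
Let $B$ be a small open ball with boundary sphere $S$. Then $B\setminus X$ is
homotopy equivalent to $S\setminus K$. By Theorem \ref{main} and Remark
\ref{facts}(a), its cohomology vanishes in degrees $\ge n+q_k$. Alexander
duality identifies $\widetilde H_i(K;\Z)$ with
$\widetilde H^{2n-2-i}(S\setminus K;\Z)$.
\end{proof}

\begin{corollary}\label{lc}
Let $R$ be an $n$-dimensional local ring of a smooth complex variety, and let
$I$ define the degeneracy locus of a matrix over $R$. If $k$ is admissible,
$i>q_k$ and $H^i_I(R)\ne0$, then
\[
\injdim_RH^i_I(R)\le\dim_RH^i_I(R)<n-n_k .
\]
In particular, the following hold for any ideal $I$ of $R$ with
$H^i_I(R)\neq0$.
\begin{itemize}
\item[(i)] If $I$ has height two, $R/I$ is Cohen--Macaulay and $i\ge3$, then
both dimensions are at most $n-(i-1)^2$.
\item[(ii)] If $I$ has height three, $R/I$ is Gorenstein and $i\ge4$, then
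both dimensions are less than $n-i(i-3)/2$.
\end{itemize}
\end{corollary}

\begin{proof}
The first inequality is \cite[Theorem 3.4(b)]{L}. For the second, spread the
matrix out over a smooth variety and choose an algebraic Whitney
stratification of $X$. Remove the strata whose codimension in the ambient
variety exceeds $n_k$. Their union is closed and contains no prime $\fp$ of
$R$ of height at most $n_k$. A transversal slice of $X$ along a remaining
stratum is a degeneracy locus in a manifold of dimension at most $n_k$. By
Corollary \ref{link} and Remark \ref{facts}(b), $H^i_I(R)_\fp=0$ for all such
$\fp$.

For (i) and (ii) use Remark \ref{facts}(c). In (i) take $k=i-2$. In (ii) take
the even member of $\{i-3,i-2\}$.
\end{proof}

\begin{corollary}\label{lef}
Let $k$ be admissible.
\begin{itemize}
\item[(i)] If $Y$ is compact, {\rm(P1)} holds and $n\le n_k$, then the pair
$(Y,X)$ is $(n-q_k)$-connected.
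\item[(ii)] Let $X\subset\PP^n$ be arithmetically Cohen--Macaulay of
codimension $c=2$ with $n+1<(k+1)^2$, or arithmetically Gorenstein of
codimension $c=3$ with $k$ even and $n+1\le k(k+3)/2$. Then
$H_i(\PP^n,X;\Z)=0$ for $i\le n-k-1$. If $X$ is irreducible and $n>2c$, then
also $\pi_i(\PP^n,X)=0$ for $i\le n-k-1$.
\end{itemize}
\end{corollary}

\begin{proof}
(i) Let $\rho$ be a $q_k$-convex Morse exhaustion of $U$. The critical points
of $-\rho$ have index at least $n-q_k+1$. So, for a regular value $s$, the
manifold $Y$ is obtained up to homotopy from $X\cup\{\rho\ge s\}$ by attaching
cells of dimension at least $n-q_k+1$. For large $s$, the set
$X\cup\{\rho\ge s\}$ lies in a neighborhood of $X$ which strongly deformation
retracts onto $X$. Hence a disc of dimension at most $n-q_k$ with boundary in
$X$ can be deformed into $X$ relative to its boundary.

(ii) Apply Corollary \ref{link} and Remark \ref{facts}(c) to the affine cone
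over $X$. This gives $H_i(S^{2n+1},K;\Z)=0$ for $i\le n-k-1$. The pair
$(S^{2n+1},K)$ is a circle bundle over $(\PP^n,X)$. The Gysin sequence
\[
H_i(S^{2n+1},K)\to H_i(\PP^n,X)\to H_{i-2}(\PP^n,X)
\]
gives the first assertion by induction on $i$. An irreducible subvariety of
$\PP^n$ of dimension greater than $n/2$ is simply connected \cite[\S5]{FL2}.
The second assertion now follows from the relative Hurewicz theorem.
\end{proof}

\begin{remark}
The proof depends on the matrix. It does not apply to Cohen--Macaulay ideals
of higher codimension that have no determinantal description, and it gives no
bound on the number of equations needed to define $X$.
\end{remark}

\end{document}
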